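\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\px}{\partial_x}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Pe}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Loc}{\mathcal{S}}
\newcommand{\rad}{\mathrm{rad}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\title{Solutions with prescribed solitary waves and radiation\\ for the gravity water wave equations in finite depth}
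\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the supercritical Schr\"odinger equation, Combet obtained families of multi-solitons by estimating backwards in time, with no monotonicity, the distance to a very accurate reference solution. We use a similar backward scheme for two-dimensional gravity water waves over a flat bottom. We fix any number of small solitary waves with different speeds, and a linear wave of any size whose Fourier transform is smooth and compactly supported away from the origin. We construct a solution which is asymptotic to their sum as $t\to+\infty$, up to a logarithmic correction in the phase of the linear wave. Even without solitary waves, these seem to be the first nontrivial solutions of the equations known to exist for all large times and to disperse. We do not address uniqueness.
\end{abstract}

\section{Introduction}

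\subsection{The water wave equations}

We study an irrotational perfect fluid filling $\{(x,Y)\in\R^2 : -1<Y<\eta(t,x)\}$, with gravity equal to $1$ and no surface tension. The unknown is $U=(\eta,u)$, where $u$ is the $x$-derivative of the surface trace of the velocity potential. The stream function $\theta$ solves
\begin{equation}\label{eq:stream}
\Delta\theta=0,\qquad \theta|_{Y=-1}=0,\qquad (\theta_Y-\eta_x\theta_x)|_{Y=\eta}=u.
\end{equation}
We set $K(\eta)u=\theta|_{Y=\eta}$, so that $-\px K(\eta)\px$ is the Dirichlet--Neumann operator. With $\zeta=\eta_x$, the vertical and horizontal velocities at the surface are
\[ B=\frac{\zeta u-\px K(\eta)u}{1+\zeta^2},\qquad V=u-\zeta B, \]
and the Zakharov--Craig--Sulem system reads
\begin{equation}\label{WW}\tag{WW}
\partial_tU+\px\Phi(U)=0,\qquad \Phi(U)=\Big(K(\eta)u,\ \eta+\tfrac12u^2-\tfrac12(1+\zeta^2)B^2\Big).
\end{equation}
We will use three structural facts.
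\begin{itemize}
\item If $\sigma$ exchanges the two components, then $\sigma\Phi$ is the gradient of the energy $\frac12\int uK(\eta)u+\eta^2$. Hence $\sigma D\Phi(U)$ is symmetric.
\item $\Phi$ commutes with $x\mapsto-x$. Hence $U(-t,-x)$ is a solution whenever $U$ is.
\item $(\eta,-u)(t,-x)$ is a solution whenever $(\eta,u)$ is.
\end{itemize}

\subsection{Solitary waves and radiation}

Let $c>1$ be close to $1$ and $\eps=(1-c^{-2})^{1/2}$. Then \eqref{WW} has a solitary wave $Q_c(x-ct)$, which is even and smooth. Its derivatives of any order $n\geq0$ are $O(e^{-\eps|x|})$ at infinity, and are uniformly $O(\eps^2)$ as $\eps\to0$ (see \cite{FH,AT} and \cite[Theorem 5.1]{PS}). The last symmetry above defines $Q_c$ for $c<-1$.

Linear waves are governed by $D\Phi(0)=\K(D)$, where $D=-i\px$ and
\[ \K(\xi)=\begin{pmatrix}0&K_0(\xi)\\1&0\end{pmatrix},\qquad K_0(\xi)=\frac{\tanh\xi}{\xi}. \]
The dispersion relation $\omega(\xi)=\xi\sqrt{K_0(\xi)}$ is odd. On $(0,+\infty)$, one has $\omega''<0$, and $\omega'$ decreases from $1$ to $0$. For $0<|y|<1$, define $\xi_*(y)>0$ by $\omega'(\xi_*)=|y|$, and let
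\[ \Omega_*=\sgn(y)\,\omega(\xi_*),\qquad \phi=y\xi_*-\Omega_*,\qquad r=(1,\xi_*/\Omega_*). \]
Given a complex-valued profile $A\in C_c^\infty((-1,1)\setminus\{0\})$, we define the \emph{radiation} by
\begin{equation}\label{eq:rad}
U_\rad(t,x)=\frac{2}{\sqrt t}\re\big(A(y)e^{i\Theta}\big)\,r(y),\qquad \Theta=t\phi(y)-\gamma(y)|A(y)|^2\log t,\qquad y=\frac xt.
\end{equation}
Here $\gamma$ is a smooth real function, independent of $A$, given by \eqref{eq:gamma}. Without the logarithm, \eqref{eq:rad} is the stationary phase approximation of the general linear wave with Fourier transform in $C_c^\infty(\R\setminus\{0\})$. Such waves are dense in the energy space.

According to the soliton resolution conjecture, global solutions should split into solitary waves and radiation. We are interested in the converse problem: \emph{is a given sum of solitary waves and radiation the asymptotic state of a solution of \eqref{WW}?} The closest results are the following.
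\begin{itemize}
\item For semilinear models, multi-solitons were constructed by Merle \cite{Merle}, Martel \cite{Martel}, C\^ote, Martel and Merle \cite{CMM} and Combet \cite{Combet}. C\^ote \cite{Cote} added a prescribed linear wave for the quartic KdV equation. Modified wave operators for the Schr\"odinger equation go back to Ozawa \cite{Ozawa}, and expansions to all orders appear in Lindblad and Soffer \cite{LS}.
\item For water waves with strong surface tension, Ming, Rousset and Tzvetkov \cite{MRT} constructed multi-solitons without radiation. They use the coercivity of the linearized energy, which has infinitely many negative directions for \eqref{WW}.
\item Small localized gravity waves are global and disperse in infinite depth \cite{IP,AD,IT}, and in finite depth in dimension three \cite{Wang}. For \eqref{WW} itself, dispersive solutions are only known on long finite time intervals: see the cubic lifespan of Harrop-Griffiths, Ifrim and Tataru \cite{HIT}, and the KdV and Schr\"odinger approximations \cite{Craig,SW,DSW}.
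\end{itemize}

\subsection{Main result and outline of the paper}

\begin{theo}\label{th:main}
There exists $c_*>1$ with the following property. Let $N\geq0$, let $c_1,\dots,c_N$ be distinct speeds with $1<|c_j|\leq c_*$, and let $x_1,\dots,x_N\in\R$. Let $A\in C_c^\infty((-1,1)\setminus\{0\})$ and $s\in\mathbb N$. Then there exist $T,C>0$ and a classical solution $U\in C([T,+\infty),H^s\times H^s)$ of \eqref{WW} such that the difference
\[ \varrho(t)=U(t)-\sum_{j=1}^NQ_{c_j}(\cdot-c_jt-x_j)-U_\rad(t) \]
satisfies, for all $t\geq T$,
\[ \|\varrho(t)\|_{H^s}\leq Ct^{-1/2},\qquad \|\varrho(t)\|_{W^{s,\infty}}\leq Ct^{-3/4}. \]
\end{theo}

\begin{rem}
The point of the theorem is the case $A\neq0$, which to our knowledge is new even for $N=0$. No smallness is required of $A$, and $\|U_\rad(t)\|_{L^2}^2\to2\int|A|^2|r|^2$. The solitary waves may travel in both directions, and $c_*$ does not depend on $N$. They are taken small mainly because we use the linear stability theorem of Pego and Sun \cite{PS}. We prove neither uniqueness nor the direct part of the conjecture.
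\end{rem}

The scheme shares its general outline with \cite{Combet}. There, the equation is solved backwards from times $S_n\to+\infty$, as in \cite{Merle,Martel}, but the solution is compared with an exact multi-soliton instead of the sum of the solitons. The source term is then so small that it suffices to bound the derivative of an energy by $Ct^{-1/2}$ times this energy, whatever its sign. A few directions attached to each soliton are estimated separately.

Here, the reference is a function $U^a$ which solves \eqref{WW} up to all powers of $1/t$. (Approximations of high order are also used in \cite{Grenier,MRT}.) The radiation is of size $t^{-1/2}$, so the natural energy has the same variation as in \cite{Combet}. However, a polynomially small source only tolerates a variation $C/t$, where $C$ may be large but no logarithm is allowed. Most of the work consists in reaching this rate.

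Section \ref{sec:prel} collects facts on \eqref{WW} and its linearization. In Section \ref{sec:constr}, we deduce Theorem \ref{th:main} from uniform estimates, which we then prove by three arguments.
\begin{itemize}
\item Around the radiation, we modify the energy by a normal form, as in \cite{HITW}. Long waves are resonant and must be measured with a larger weight, a device related to the one in \cite{DSW}.
\item Backwards in time, linear waves go from the slower solitary waves to the faster ones. A splitting of the error, in the spirit of Mizumachi \cite{Miz}, therefore lets us treat the solitary waves one at a time.
\item The highest derivatives are controlled by the wave action, the adiabatic invariant of \cite{BG}.
\end{itemize}
The function $U^a$ is constructed in Appendix \ref{app:A}, and the equations for the highest derivatives are derived in Appendix \ref{app:B}.

\section{Preliminary results}\label{sec:prel}

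\begin{notation}
\begin{enumerate}[(a)]
\item $\|\cdot\|_s$ is the norm of $H^s(\R)$, $\|\cdot\|=\|\cdot\|_0$, and $(\cdot,\cdot)$ is the real scalar product of $L^2$.
\item $\Lambda=(1+D^2)^{1/2}$, $\Hi=\px K_0(D)=i\tanh D$, and $\Pi=1-i\Hi$.
\item $\Res(U)=\partial_tU+\px\Phi(U)$ and $L(U)=-\px D\Phi(U)$.
\item $D_t=\partial_t+V\px$, and $a=1+D_tB$ is the Taylor coefficient. For a solution, it is the function of $U(t)$ given by $a=1-DB(U)\px\Phi(U)+VB_x$.
\item A function is $O_\infty(t^{-\alpha})$ if it is uniformly $O(t^{-\alpha})$, as well as each of its derivatives in $(t,x)$.
\item All the surfaces considered satisfy $\|\eta\|_{W^{1,\infty}}\leq1/2$.
\end{enumerate}
\end{notation}

\subsection{The nonlinearity and the Cauchy problem}

The first lemma says that $\Phi$ is local up to exponential tails. We write $|W|_{s,p,\rho}=\sum_{n\leq s}\|\rho\,\px^nW\|_{L^p}$.

\begin{lem}\label{lem:local}
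There exist $\beta_0\in(0,1/2]$ and an integer $\ell\geq3$ such that, for all $s\in\mathbb N$, each $F\in\{\Phi,V,B\}$ is smooth from $W^{s+\ell,\infty}$ to $W^{s,\infty}$. Moreover, let $m\geq1$, $p\in\{2,\infty\}$, and let $\rho_i>0$ be weights with $\sum_i\mathrm{Lip}(\log\rho_i)\leq\beta_0$. Then, for $U$ in a bounded set of $W^{s+\ell,\infty}$,
\[ \big|D^mF(U)[W_1,\dots,W_m]\big|_{s,p,\rho_1\cdots\rho_m}\leq C|W_1|_{s+\ell,p,\rho_1}\prod_{i\geq2}|W_i|_{s+\ell,\infty,\rho_i}. \]
Finally, if $\eta\in W^{s+1,\infty}$ and $|\beta|\leq\beta_0$, then $K(\eta)$ maps $e^{\beta x}H^{s-1/2}$ to $e^{\beta x}H^{s+1/2}$.
\end{lem}

\begin{proof}
Set $Y=-1+(1+\eta)Y'$. Problem \eqref{eq:stream} becomes
\[ \iint_{\R\times(0,1)}P\nabla\theta\cdot\nabla\varphi=\int u\,\varphi|_{Y'=1},\qquad P=\begin{pmatrix}1+\eta&-Y'\zeta\\-Y'\zeta&\frac{1+Y'^2\zeta^2}{1+\eta}\end{pmatrix}, \]
for all $\varphi\in H^1$ vanishing at $Y'=0$. By Poincar\'e's inequality, this form is coercive. If $\beta_0$ is small, it remains so after conjugation by any weight $\rho(x)$ with $\mathrm{Lip}(\log\rho)\leq2\beta_0$. We may assume $\rho$ smooth, by mollifying $\log\rho$.

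Differentiating in $x$, we obtain weighted $H^1$ bounds on $\px^s\theta$, and the last assertion follows by taking traces. Multiplying the weight by $e^{-\beta_0\langle x-x_0\rangle}$ and using the Sobolev embedding near $x_0$, we also bound $\rho\nabla\px^s\theta$ in $L^\infty_xL^2_{Y'}$ by weighted $L^\infty$ norms of the data.

A derivative of $\theta$ with respect to $U$ is a finite sum of compositions of the solution operator with multiplications by derivatives of $P$. Each multiplication involves some of the $W_i$ and multiplies the weight by the corresponding $\rho_i$. This gives the estimate for $K(\eta)u$. The maps $\Phi,V,B$ are smooth pointwise functions of $\eta,\zeta,u,Ku,\px Ku$.
\end{proof}

If $\eta$ varies in the direction $h$, then differentiating \eqref{eq:stream} shows that the variation of $\theta$ solves \eqref{eq:stream} with datum $-\px(Bh)$. This gives the classical formula (see \cite{Lannes,PS})
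\begin{equation}\label{eq:shape}
DK(\eta)[h]u=Vh-K(\eta)\px(Bh).
\end{equation}
By induction, each $\Phi_m=D^m\Phi(0)/m!$ is a finite sum of compositions of $\px$, $K_0(D)$ and products. Its multilinear symbol $\Phi_m(\xi_1,\dots,\xi_m)$ is \emph{real}, because $\Phi$ is real and commutes with $x\mapsto-x$.

Next we use Cauchy integrals, as in \cite{Wu}. Let $\Gamma=x+i\eta$, $\Gamma^*=\overline\Gamma-2i$ and $\mathsf k(w)=e^{-w^2}/w$. We call $f\in L^2$ a \emph{holomorphic trace} if
\begin{equation}\label{eq:cauchy}
i\pi f(x)=\int\bar f\,\mathsf k(\Gamma^*-\Gamma(x))\,d\Gamma^*-\mathrm{p.v.}\!\int f\,\mathsf k(\Gamma-\Gamma(x))\,d\Gamma.
\end{equation}

\begin{lem}\label{lem:cauchy}
\begin{enumerate}[(i)]
\item $V-iB$ is a holomorphic trace. If $f\in H^1$ is a holomorphic trace, so is $f_x/\Gamma'$.
\item Let $\eta,m\in W^{n+2,\infty}$. Then $[\Pi,m]$ maps $L^2$ to $H^n$. On holomorphic traces, $\Pi(mf)=\mathcal Rf$, where $\mathcal R:L^2\to H^n$ is bounded and depends smoothly on $(\eta,m)$. The same holds with a weight $e^{\beta x}$, $|\beta|\leq\beta_0$.
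\end{enumerate}
\end{lem}

\begin{proof}
The function $\theta_Y+i\theta_x$ is holomorphic, is real on the bottom, and has trace $V-iB$. Extend it by reflection; then \eqref{eq:cauchy} is Plemelj's formula. The second part of (i) follows by differentiating \eqref{eq:cauchy} and integrating by parts.

The kernel $\mathrm{p.v.}\,\mathsf k(x'-x)$ defines the multiplier $i\pi\,\mathrm{erf}(D/2)$, which differs from $\pi\Hi$ by a smoothing operator. The kernels
\[ \Gamma'(x')\mathsf k(\Gamma(x')-\Gamma(x))-\mathsf k(x'-x),\qquad \mathsf k(\Gamma^*(x')-\Gamma(x)),\qquad (m(x')-m(x))\mathsf k(x'-x) \]
have $n$ bounded derivatives in $x$, with Gaussian decay in $x-x'$. This proves (ii).
\end{proof}

Since $\Gamma'(V-iB)=u+i\px K(\eta)u$, we have
\begin{equation}\label{eq:smoothing}
\px(K(\eta)-K_0)u=\im\Pi\big(\Gamma'(V-iB)\big).
\end{equation}
So this operator maps $H^\ell$ to $H^n$, with or without weight, and depends smoothly on $\eta\in W^{n+\ell,\infty}$.

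For the Cauchy problem, we set
\[ \E_k(U)=\|\eta\|_{k+1}+\|u\|_k+\|\px^ku-B\px^k\zeta\|_{1/2}. \]
A bound on $\E_k$ is equivalent to a bound on the energy of order $k+1$ of \cite{Lannes}.

\begin{theo}[{\cite[Theorem 4.16]{Lannes}}]\label{th:lwp}
Let $k\geq5$ and $E_0>0$. There exist $T_*>0$ and $E_1\geq E_0$ such that any datum with $\E_k\leq E_0$, $1+\eta\geq1/2$ and $a\geq1/2$ generates a unique solution $U\in C([-T_*,T_*],H^1\times H^1)$ with $\E_k(U(t))\leq E_1$.
\end{theo}

\subsection{The linearized equation}\label{sec:lin}

Let $U(t,x)$ be smooth with bounded derivatives and such that $a\geq1/2$. It need not be a solution. Consider
\begin{equation}\label{eq:lin}
\partial_tW=L(U)W+G,
\end{equation}
and introduce Alinhac's good unknown $h=W_1$, $v=W_2-\px(Bh)$. By \eqref{eq:shape},
\[ D\Phi(U)W=\big(Vh+Kv,\ h+Vv+VB_xh+B\px(Vh+Kv)\big), \]
so that \eqref{eq:lin} becomes
\[ h_t+\px(Vh+Kv)=G_1,\qquad v_t+\px(Vv+ah)=G_2-\px(BG_1). \]
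Fix $s\geq\ell+1$. Let $p=\Lambda^s(\sqrt a\,h)$, $q=\Lambda^sK_0^{1/2}v$ and $\Lambda_*=i\omega(D)\Lambda^s$. For $G=0$, we find
\begin{align*}
D_tp+i\sqrt a\,\omega(D)q&=\Lambda^s\Big[\Big(\frac{D_ta}{2a}-V_x\Big)\sqrt a\,h\Big]-[\Lambda^s,V]\px(\sqrt a\,h)-[\Lambda^s,\sqrt a]\Hi v-\Lambda^s\sqrt a\,\px(K-K_0)v,\\
D_tq+i\sqrt a\,\omega(D)p&=-[\Lambda_*,V]v-[\Lambda_*,\sqrt a]\sqrt a\,h.
\end{align*}
In general, $w=(p+q,p-q)$ thus satisfies
\begin{equation}\label{eq:w}
w_t+Vw_x=\sqrt a\,\D w+\mathcal Cw+g,\qquad \D=-i\,\mathrm{diag}(\omega(D),-\omega(D)),
\end{equation}
with $\|W\|_{s-1}\lesssim\|w\|\lesssim\|W\|_{s+1}$ and $\|g\|\lesssim\|G\|_{s+1}$. By \eqref{eq:smoothing}, the operator $\mathcal C$ is bounded on $L^2$. It is a smooth function of $(\eta,V,a-1,a_t)\in W^{n,\infty}$ for some $n=n(s)$, and it vanishes at the origin.

The multipliers above are holomorphic for $|\im\xi|<1$, so all this remains true with a weight $e^{\beta x}$, $|\beta|\leq\beta_0$. As a symmetric hyperbolic system, \eqref{eq:w} is well-posed in $L^2$ and propagates these weights.

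Assume that $(\eta,V,a-1,a_t)$ has norm $\mu\leq1$ in $W^{n,\infty}$. Given a function $X(t)$, set $w_\beta=e^{-\beta(x-X(t))}w$. Then
\begin{equation}\label{eq:weighted}
\frac12\frac d{dt}\|w_\beta\|^2\geq(\beta\dot X-C\mu)\|w_\beta\|^2-\big(|\im\omega(D-i\beta)|w_\beta,w_\beta\big)-\|g_\beta\|\|w_\beta\|.
\end{equation}
Since $|\omega'|\leq1$ on $\R$, we have $|\im\omega(\xi-i\beta)|\leq\min\big(|\beta|+C\beta^2,\,C\langle\xi\rangle^{-1/2}\big)$.

\subsection{Linearized operator around a solitary wave}\label{sec:PS}

Let $Q=Q_c$ with $c>1$, and let $\beta=\eps/4$. We denote by $z$ the space variable in the moving frame, and set $\A=L(Q)+c\partial_z$. Let $\mathcal X_{\pm}$ be the space with norm $\|e^{\pm\beta z}h\|+\|e^{\pm\beta z}v\|_{-1/2}$, where $(h,v)$ is the good unknown at $Q$. Up to constants, this norm lies between $\|e^{\pm\beta z}W\|_{-1}$ and $\|e^{\pm\beta z}W\|_1$.

\begin{theo}[{\cite[Theorem 3.1]{PS}}]\label{th:PS}
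For $\eps$ small enough, $\A$ generates a $C^0$ semigroup on $\mathcal X_+$. There is an invariant topological decomposition $\mathcal X_+=\mathrm{span}(Q',Q^\sharp)\oplus\mathcal X_+^\perp$, where $\A Q'=0$ and $\A Q^\sharp=-Q'$. On $\mathcal X_+^\perp$, the operator $\A$ is invertible and $\|e^{t\A}\|\leq Ce^{-\delta t}$ for $t\geq0$, with $\delta>0$.
\end{theo}

In \cite{PS}, the second unknown is the primitive of $v$. This is equivalent, since $\partial_z$ is an isomorphism between the weighted spaces involved.

Let $\Loc$ be the space of smooth functions which are $O(e^{-b|z|})$ for every $b<\eps/2$, with all their derivatives. Let $\chi$ be smooth, equal to $0$ for $z\leq-1$ and to $1$ for $z\geq1$.

\begin{cor}\label{cor:solve}
\begin{enumerate}[(i)]
\item $(\A W,\sigma Q)=0$ for every smooth $W$ whose derivatives are $O(e^{\beta|z|})$. Moreover $(Q^\sharp,\sigma Q)\neq0$, and the coordinate of $W\in\mathcal X_+$ along $Q^\sharp$ is $(W,\sigma Q)/(Q^\sharp,\sigma Q)$.
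\item $Q^\sharp\in\Loc$. If $G\in\Loc$ and $(G,\sigma Q)=0$, then $G=\A(Z+\chi d)$ for some $Z\in\Loc$ and $d\in\R^2$.
\end{enumerate}
\end{cor}

\begin{proof}
The operator $\sigma(D\Phi(Q)-c)$ is symmetric and vanishes on $Q'$, which gives the identity in (i). The nonzero form $(\cdot,\sigma Q)$ therefore vanishes on the range $\R Q'\oplus\mathcal X_+^\perp$ of $\A$, and (i) follows.

For (ii), note that $\A(\chi d)\in\Loc$ by Lemma \ref{lem:local}, and that its integral is $(c-\K(0))d$. So we may assume $\int G=0$. By (i), $G=\A Z$ with $Z\in\mathcal X_+$. In the good unknown, $(c-V)h-Kv$ and $(c-V)v-ah$ belong to $e^{-\beta z}H^\infty$. Since $K$ gains one derivative, $Z\in e^{-\beta z}H^\infty$. Then
\[ (\K(D)-c)Z=\int_z^{+\infty}G-(D\Phi(Q)-D\Phi(0))Z\in\Loc. \]
For $|\im\xi|\leq\eps/2$, the partial fraction expansion of $K_0$ gives $|K_0(\xi)|\leq K_0(i\eps/2)<c^2$. Thus $(\K-c)^{-1}=(K_0-c^2)^{-1}(\K+c)$ is bounded and holomorphic in this strip, and $Z\in\Loc$. The same argument applies to $Q^\sharp$.
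\end{proof}

The reflection $z\mapsto-z$ conjugates $\A$ to $-\A$. Hence we may take $Q^\sharp$ even, and Theorem \ref{th:PS} and Corollary \ref{cor:solve}(i) also hold on $\mathcal X_-$, for the \emph{backward} semigroup $e^{-t\A}$.

\section{Construction of the solution}\label{sec:constr}

Fix parameters as in Theorem \ref{th:main}, and write $Q_j=Q_{c_j}$ and $I=\operatorname{supp}A$.

A \emph{slow symbol} of order $m$ is a function $b(t,x,\xi)$, supported in $\{x/t\in I\}$, such that $|\partial_\xi^nb|\leq C_n\langle\xi\rangle^{m-n}$ and such that its derivatives of positive order in $(t,x)$ satisfy the same bounds with an extra factor $t^{-1}$. A \emph{slow amplitude} is a slow symbol independent of $\xi$. The next proposition provides the reference solution and is proved in Appendix \ref{app:A}.

\begin{prop}\label{prop:app}
For $t$ large, there is a smooth function $U^a=\bar U+\sum_jQ_j(x-X_j(t))$ with the following properties.
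\begin{enumerate}[(i)]
\item For all $s$ and $n$, $\|U^a\|_s+\|\partial_tU^a\|_s=O(1)$ and $\|\Res(U^a)\|_s=O(t^{-n})$.
\item $X_j=c_jt+x_j+O(t^{-3/4})$ and $\dot X_j-c_j=O_\infty(t^{-3/2})$.
\item $\bar U-U_\rad$ is $O_\infty(t^{-1})$, and is $O(t^{-1/2})$ in each $H^s$. For some slow amplitudes $b_n$,
\[ \bar U=t^{-1/2}\sum_{n=\pm1}b_ne^{in\Theta}+t^{-1}\sum_{n=0,\pm2}b_ne^{in\Theta}+O_\infty(t^{-3/2}). \]
\item For some $\delta>0$, on $\{|x-c_jt|\leq\delta t\}$, one has $\bar U=O_\infty(t^{-3/2})$ and $(\partial_t+\dot X_j\px)\bar U=O_\infty(t^{-5/2})$.
\end{enumerate}
\end{prop}

\subsection{Compactness argument assuming uniform estimates}

\begin{prop}\label{prop:unif}
For every large integer $k$, there is $E_0\geq\sup_t\E_k(U^a(t))$ such that, for every $E_1\geq E_0$, there are $\kappa\geq k$ and $T>0$ with the following property. Let $U=U^a+W$ solve \eqref{WW} on $[T',S]\subset[T,+\infty)$, with $W(S)=0$ and
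\begin{equation}\label{eq:boot}
\|W(t)\|\leq t^{-\kappa},\qquad\E_k(U(t))\leq E_1\qquad\text{for }t\in[T',S].
\end{equation}
Then $\|W(t)\|\leq\frac12t^{-\kappa}$ and $\E_k(U(t))\leq E_0$ on $[T',S]$. Moreover $a\geq1/2$ and $\|\eta\|_{W^{1,\infty}}\leq1/2$ there.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $k\geq s+\ell+4$ large, and let $E_1$ be associated with $E_0$ by Theorem \ref{th:lwp}. Let $S_n\to+\infty$, and let $U_n=U^a+W_n$ be the solution with $W_n(S_n)=0$. Let $T'\geq T$ be the infimum of the times down to which $U_n$ exists and satisfies \eqref{eq:boot}.

Suppose $T'>T$. By Proposition \ref{prop:unif}, we can apply Theorem \ref{th:lwp} at a time close to $T'$. This extends $U_n$ below $T'$ with $\E_k\leq E_1$, and the first bound in \eqref{eq:boot} persists by continuity. This contradiction shows that $T'=T$.

Now $W_n$ is bounded in $H^k$ and $\partial_tW_n$ is bounded in $L^2$. By Ascoli's theorem, a subsequence converges to some $W$ in $C_{\mathrm{loc}}([T,+\infty),H^{k-1}_{\mathrm{loc}})$. Lemma \ref{lem:local}, with the weight $e^{-\beta_0|x|}$, shows that $U^a+W$ solves \eqref{WW}. The limit satisfies the same bounds as $W_n$. By interpolation, it is continuous in $H^{k-1}$ and $\|W(t)\|_{k-1}\leq Ct^{-\kappa/k}\leq Ct^{-1}$. We conclude by (ii) and (iii) of Proposition \ref{prop:app}.
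\end{proof}

\subsection{Proof of Proposition \ref{prop:unif}}

Below, constants do not depend on $T$, $T'$ or $S$, and $T$ is chosen last. By interpolation, \eqref{eq:boot} gives $\|W\|_{k-1}\lesssim t^{-1}$. The assertions on $a$ and $\eta$ follow, for $c_*$ close to $1$ and $T$ large.

We set $s_1=\ell+3$, $s_2=2\ell+6$, $z_j=x-X_j(t)$ and $\beta_j=\frac14(1-c_j^{-2})^{1/2}$. The first two steps concern linear equations.

\subsubsection{Control of the flow linearized at the radiation}

Denote by $\mathcal GG$ the solution of $\partial_tW=L(\bar U)W+G$ on $[T',S]$ such that $W(S)=0$.

\begin{lem}\label{lem:rad}
There exist $\kappa_*\geq5$ and $0<\beta'\leq\min_j\beta_j$ such that the following holds.
\begin{enumerate}[(i)]
\item If $\nu\geq\kappa_*$ and $\|G(t)\|_{s_2+1}\leq t^{-\nu}$, then $\|\mathcal GG(t)\|_{s_2-1}\leq Ct^{2-\nu}$.
\item If $\pm c_j>0$ and $\|e^{\mp\beta'z_j}G(t)\|_{s_2+1}\leq1$, then $\|e^{\mp\beta'z_j}\mathcal GG(t)\|_{s_2-1}\leq C$.
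\end{enumerate}
\end{lem}

Part (ii) follows by integrating \eqref{eq:weighted} backwards, with $\beta=\pm\beta'$ small and $\mu\lesssim t^{-1/2}$, since $|c_j|>1$.

For part (i), we need some symbolic calculus. Let $\xi_0=\Theta_x$ and $\Omega_0=\sgn(y)\,\omega(\xi_0)$, for $y=x/t$ near $I$. There, $\xi_0$ stays in a compact subset of $(0,+\infty)$, and its derivatives are $O(t^{-1})$. With $\mu_0=-\gamma|A|^2$, we have
\[ \xi_0=\xi_*+\mu_0'\frac{\log t}t,\qquad \Theta_t=-\Omega_*-y\mu_0'\frac{\log t}t+\frac{\mu_0}t. \]
Since $\omega'(\xi_*)=|y|$, the logarithms cancel in
\begin{equation}\label{eq:eikonal}
\Theta_t+\Omega_0=O_\infty(t^{-1}).
\end{equation}

For a slow symbol $b$, set $\Op_n(b)=e^{in\Theta}b(t,x,D)$. If $b'$ is a slow symbol or a Fourier multiplier, then
\begin{equation}\label{eq:calc}
b'(t,x,D)\Op_n(b)=\Op_n\big(b'(t,x,\xi+n\xi_0)\,b\big)+t^{-1}\mathcal R(t).
\end{equation}
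Here $\mathcal R(t)$ is a bounded family of pseudodifferential operators, whose order is the sum of the orders of $\partial_\xi b'$ and $b$. Indeed, the symbol of the left side is $b'(t,x,\xi+D_{x'})(e^{in\Theta}b)(x')$ taken at $x'=x$. We apply Taylor's formula to $b'$ at $\xi+n\xi_0(t,x)$, and note that $(D_{x'}-n\xi_0(t,x))(e^{in\Theta}b)(x')$ and its derivatives gain a factor $\langle x-x'\rangle/t$.

Matrix entries are indexed by signs $\iota,\iota'$. Set
\[ \Delta_n^{\iota\iota'}=n\Omega_0+\iota'\omega(\xi)-\iota\,\omega(\xi'),\qquad\text{where }\xi'=\xi+n\xi_0. \]
Products and quotients by $\Delta_n$ are taken entry by entry. For $b$ of order $0$, \eqref{eq:eikonal} and \eqref{eq:calc} give
\begin{equation}\label{eq:homol}
\partial_t\Op_n(b)+[\Op_n(b),\D]=\Op_n(-i\Delta_nb)+O_{L^2\to L^2}(t^{-1}).
\end{equation}

\begin{claim}\label{cl:res}
\begin{enumerate}[(a)]
\item $\Delta_{\pm1}^{\iota\iota'}$ can vanish only if $\xi=0$ or $\xi'=0$. Away from these points, $1/\Delta_{\pm1}^{\iota\iota'}$ is a symbol of order $0$, and of order $-1/2$ if $\iota\neq\iota'$.
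\item For $\xi'$ near $0$, the functions $\xi'/\Delta_{\pm1}^{\iota\iota'}$ and $1/\Delta_{\pm2}^{\iota\iota'}$ are smooth in $(\xi_0,\xi')$.
\end{enumerate}
\end{claim}

\begin{proof}
One of the numbers $\xi_0,|\xi|,|\xi'|$ is the sum of the two others. If none is zero, their images by $\omega$ satisfy the strict triangle inequalities, as $\omega$ is increasing and strictly concave on $[0,+\infty)$. When $|\xi|\to\infty$, $\Delta_{\pm1}^{\iota\iota'}$ tends to $\pm\Omega_0$ if $\iota=\iota'$, and is of size $|\xi|^{1/2}$ otherwise. This proves (a).

At $\xi'=0$, we have $|\partial_\xi\Delta_{\pm1}^{\iota\iota'}|\geq1-\omega'(\xi_0)>0$, while $|\Delta_{\pm1}^{\iota\iota'}|$ is either identically $0$ or equal to $2\omega(\xi_0)$. Also $|\Delta_{\pm2}^{\iota\iota'}|\geq2\omega(\xi_0)-\omega(2\xi_0)>0$. This proves (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rad}(i)]
Let $W=\mathcal GG$, and let $w$ be as in \eqref{eq:w} with $s=s_2$. Fix even cutoffs $\chi_0,\chi_1$, supported so close to $0$ that Claim \ref{cl:res}(b) applies, with $\chi_0=1$ near $0$ and $\chi_1=1$ on the support of $\chi_0$.

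\emph{Step 1: long waves.} We construct a function $\mathbf n$ such that
\begin{gather}
\|\mathbf n-\chi_0(D)w\|\lesssim t^{-1/2}\|w\|,\label{eq:n1}\\
\|\partial_t\mathbf n-\D\mathbf n\|\lesssim t^{-1}\|\mathbf n\|+t^{-3/2}\|w\|+\|G\|_{s+1}.\label{eq:n2}
\end{gather}
Let $\tilde w=\Lambda^s(W_1+K_0^{1/2}W_2,\,W_1-K_0^{1/2}W_2)$, so that $\|\tilde w-w\|_{-1}\lesssim t^{-1/2}\|w\|$. By Lemma \ref{lem:local},
\[ D\Phi(\bar U)W=\K(D)W+2\Phi_2[\bar U,W]+3\Phi_3[\bar U,\bar U,W]+O_{L^2}(t^{-3/2}\|W\|_\ell). \]
Using Proposition \ref{prop:app}(iii) and \eqref{eq:calc}, we deduce that
\[ \partial_t\tilde w=\D\tilde w+t^{-1/2}\mathcal F_1\tilde w+t^{-1}\mathcal F_2\tilde w+O\big(t^{-3/2}\|w\|+\|G\|_{s+1}\big) \]
in some Sobolev space of negative index, where
\[ \mathcal F_1=\sum_{n=\pm1}\Op_n(\xi'e_n),\qquad\mathcal F_2=\sum_{n=0,\pm2}\Op_n(e_n). \]
The $e_n$ are slow symbols of finite order. The factor $\xi'$ comes from the derivative in $L=-\px D\Phi$.

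By Claim \ref{cl:res}(b), we may define
\[ \mathcal M_1=\sum_{n=\pm1}\Op_n\Big(\frac{\chi_1(\xi')\xi'e_n}{i\Delta_n}\Big),\qquad\mathcal M_2=\sum_{n=\pm2}\Op_n\Big(\frac{\chi_1(\xi')e_n'}{i\Delta_n}\Big), \]
where the $e_n'$ are given by $\mathcal F_2+\mathcal M_1\mathcal F_1=\sum_{n=0,\pm2}\Op_n(e'_n)+O(t^{-1})$. Set
\[ \mathbf n=\chi_0(D)\big(1+t^{-1/2}\mathcal M_1+t^{-1}\mathcal M_2\big)\tilde w. \]
Because of $\chi_0(D)$, losses of derivatives do not matter in this step. Then \eqref{eq:n1} is clear. By \eqref{eq:homol} and \eqref{eq:calc}, the oscillating terms cancel in the equation of $\mathbf n$, which leaves
\[ \partial_t\mathbf n-\D\mathbf n=t^{-1}\chi_0(D)\Op_0(e_0')\tilde w+O_{L^2}\big(t^{-3/2}\|w\|+\|G\|_{s+1}\big). \]
Since $[\chi_0(D),\Op_0(e_0')]=O(t^{-1})$, we obtain \eqref{eq:n2}.

\emph{Step 2: the other frequencies.} Write \eqref{eq:w} as $w_t=\D w+\mathcal Bw+g$, with $\mathcal B=-V\px+(\sqrt a-1)\D+\mathcal C$. Each of $\eta,V,a-1,a_t$ has the form $t^{-1/2}\sum_\pm b_\pm e^{\pm i\Theta}+O_\infty(t^{-1})$, with slow amplitudes $b_\pm$.

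We replace the bounded operator $\mathcal B+\mathcal B^*$ by its linear part in these coefficients, at a cost $O(t^{-1})$. This linear part consists of the multiplications and commutators of Section \ref{sec:lin}, and of a term containing $DK(0)[\eta]=\eta+\Hi\eta\Hi$. For the latter, both $1-\tanh\xi\tanh\xi'$ and the derivative of $\tanh$ decay rapidly. So \eqref{eq:calc} gives slow symbols $d_{\pm1}$ of order $0$ such that
\[ \frac d{dt}\|w\|^2=t^{-1/2}\sum_{n=\pm1}(\Op_n(d_n)w,w)+O\big(t^{-1}\|w\|^2+\|g\|\|w\|\big). \]

Split $d_n=\chi_0(\xi)d_n+\chi_0(\xi')d_n+d_n'$. By \eqref{eq:calc} and \eqref{eq:n1}, the first two parts contribute at most
\[ Ct^{-1/2}\|\chi_0(D)w\|\|w\|+Ct^{-3/2}\|w\|^2\lesssim t^{-1}\big(t\|\mathbf n\|^2+\|w\|^2\big). \]
By Claim \ref{cl:res}(a), the operator $\mathcal N=\sum_{n=\pm1}\Op_n(d_n'/(i\Delta_n))$ has order $0$, and its off-diagonal entries have order $-1/2$. As $V\px$ is scalar and $\D$ is diagonal and skew-adjoint of order $1/2$, it follows that $\mathcal N\mathcal B+\mathcal B^*\mathcal N$ is bounded on $L^2$, with norm $O(t^{-1/2})$.

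We now set
\[ H_0=\|w\|^2+t^{-1/2}(\mathcal Nw,w)+t\|\mathbf n\|^2, \]
which is comparable to $\|w\|^2+t\|\mathbf n\|^2$. By \eqref{eq:homol}, the terms containing $d_n'$ cancel in $H_0'$. Together with \eqref{eq:n2}, this yields
\[ |H_0'|\leq\frac{C_0}tH_0+Ct^{1/2}\|G\|_{s+1}H_0^{1/2},\qquad H_0(S)=0. \]
Therefore $H_0(t)^{1/2}\lesssim\int_t^S(t'/t)^{C_0/2}\,t'^{1/2-\nu}\,dt'\lesssim t^{3/2-\nu}$ for $\nu\geq\kappa_*:=C_0+5$.
\end{proof}

\subsubsection{Control of the flow linearized at one solitary wave}

\begin{lem}\label{lem:sol}
Assume $c_j>0$ and $\nu\geq3$. Let $W$ solve $\partial_tW=L(\bar U+Q_j(z_j))W+G$ on $[T',S]$, with $W(S)=0$. If $\|e^{-\beta_jz_j}G(t)\|_{s_1+1}\leq t^{-\nu}$, then $\|e^{-\beta_jz_j}W(t)\|_{s_1-1}\leq Ct^{2-\nu}$.
\end{lem}

\begin{proof}
We omit the index $j$, work in the variables $(t,z)$, and write $|W|_s=\|e^{-\beta z}W\|_s$.

\emph{Step 1: high frequencies.} We apply \eqref{eq:weighted} with $s=s_1$, $\beta=\eps/4$ and $\mu=O(\eps^2)+O(t^{-1/2})$. The constant in front of $\eps^2$ is absolute. So $C\mu\leq\beta/4$ for $c_*$ close to $1$ and $T$ large. Interpolating the term of order $-1/2$, we get
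\begin{equation}\label{eq:damp}
\frac d{dt}\|w_\beta\|^2\geq\beta\|w_\beta\|^2-C|W|_{-1}^2-C|G|_{s_1+1}^2.
\end{equation}

\emph{Step 2: the perturbation.} The equation reads $\partial_tW=\A W+\Pe W+G$, where
\[ \Pe=(\dot X-c)\partial_z+L(Q+\bar U)-L(Q). \]
We know that $\bar U=O_\infty(t^{-1/2})$, and that $\bar U$ and its derivatives are $O(t^{-3/2}e^{\beta|z|})$. Lemma \ref{lem:local} gives
\begin{equation}\label{eq:P1}
|\Pe W|_1\lesssim t^{-1/2}|W|_{s_1-1},\qquad|(\Pe W,\sigma Q)|\lesssim t^{-3/2}|W|_{s_1-1},\qquad|\Pe Q'|_{s_1+1}\lesssim t^{-3/2}.
\end{equation}
Because of the Jordan block of $\A$, one better estimate is needed. Differentiating $\Res(U^a)$ in $z$, we find that on $\{|z|\leq\delta t/2\}$, for $\delta$ small,
\[ \Pe Q'=\partial_t\bar U_z-\A\bar U_z-\Pe\bar U_z+O(t^{-3}). \]
We pair this with $\sigma Q$, the region $|z|\geq\delta t/2$ giving an exponentially small contribution. The term with $\A$ vanishes by Corollary \ref{cor:solve}(i). By Proposition \ref{prop:app}(iv), we obtain
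\begin{equation}\label{eq:P2}
|(\Pe Q',\sigma Q)|\lesssim t^{-5/2}.
\end{equation}

\emph{Step 3: conclusion.} In $\mathcal X_-$, decompose $W=\alpha_1Q'+\widetilde W$ with $\widetilde W=\alpha_2Q^\sharp+W^\perp$. Let
\[ M=\sup_{[T',S]}\big(t^{\nu-2}|\alpha_1|+t^{\nu-1}|\widetilde W|_{s_1-1}\big)<+\infty,\qquad M'=1+T^{-1/2}M. \]
By \eqref{eq:P1} and \eqref{eq:P2}, the source $F=\Pe W+G$ satisfies
\[ |F|_1\lesssim M't^{1-\nu},\qquad |(F,\sigma Q)|\lesssim M't^{-\nu}. \]
The second bound gives $|\dot\alpha_2|\lesssim M't^{-\nu}$, hence $|\alpha_2|\lesssim M't^{1-\nu}$. Next, $|\dot\alpha_1+\alpha_2|\lesssim|F|_1$ gives $|\dot\alpha_1|\lesssim M't^{1-\nu}$ and $|\alpha_1|\lesssim M't^{2-\nu}$. Duhamel's formula and Theorem \ref{th:PS} give $|W^\perp|_{-1}\lesssim M't^{1-\nu}$.

Finally, $\widetilde W$ solves the same equation as $W$, with source $G+\alpha_1\Pe Q'-\dot\alpha_1Q'$. Applying \eqref{eq:damp} to $\widetilde W$, we get $|\widetilde W|_{s_1-1}\lesssim M't^{1-\nu}$. Thus $M\lesssim1+T^{-1/2}M$, and so $M\lesssim1$ for $T$ large.
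\end{proof}

\subsubsection{Improvement of the decay of $W$}

We return to $W=U-U^a$ satisfying \eqref{eq:boot}. Let $\V_j=L(\bar U+Q_j(z_j))-L(\bar U)$. By Lemma \ref{lem:local},
\begin{equation}\label{eq:V}
\|\cosh(\beta_jz_j)\V_jZ\|_s\lesssim\|Z/\cosh(\beta_jz_j)\|_{s+\ell+1}.
\end{equation}
The operator $L(U^a)-L(\bar U)-\sum_j\V_j$ is a sum of integrals of $\px D^3\Phi[Q_i(z_i),Q_j(z_j),\cdot\,]$ with $i\neq j$. By the same lemma, it is exponentially small in $t$.

Set $\kappa_n=\big(2-\frac{n+1}{N+2}\big)\kappa$ for $0\leq n\leq N$. By Taylor's formula and interpolation in \eqref{eq:boot}, for $k$ large in terms of $N$,
\[ \partial_tW=L(\bar U)W+\sum_j\V_jW+G_0,\qquad\|G_0\|_{s_2+1}\lesssim\|W\|_{s_2+\ell+3}^2+t^{-2\kappa}\lesssim t^{-\kappa_0}. \]
Accordingly, we split
\[ W=W^0+\sum_jW^j,\qquad W^0=\mathcal GG_0,\qquad W^j=\mathcal G\V_jW, \]
so that
\begin{equation}\label{eq:Wj}
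\partial_tW^j=L(\bar U+Q_j(z_j))W^j+\V_j\Big(W^0+\sum_{i\neq j}W^i\Big).
\end{equation}
We take $\kappa\geq\kappa_*$. Then Lemma \ref{lem:rad}(i) gives $\|W^0\|_{s_2-1}\lesssim t^{2-\kappa_0}$.

We claim that if $c_j$ is the $n$-th positive speed in increasing order, then
\begin{equation}\label{eq:induc}
\|W^j\|_{s_2-1}\lesssim t^{2-\kappa_n}.
\end{equation}
Suppose that this is known for the smaller positive speeds. By Lemma \ref{lem:rad}(ii), $e^{-\beta'\sgn(c_i)z_i}W^i$ is bounded in $H^{s_2-1}$ for every $i\geq1$. Hence, if $c_i>c_j$ or $c_i<0$, then $W^i/\cosh(\beta_jz_j)$ is $O(e^{-\beta'|c_i-c_j|t})$ in $H^{s_2-1}$. The remaining $W^i$ with $i\neq j$ are $O(t^{2-\kappa_{n-1}})$ by induction.

So \eqref{eq:V} and Lemma \ref{lem:sol}, applied to \eqref{eq:Wj}, give $\|e^{-\beta_jz_j}W^j\|_{s_1-1}\lesssim t^{4-\kappa_{n-1}}$. Using \eqref{eq:V} again, we obtain $\|\V_jW\|\lesssim t^{4-\kappa_{n-1}}$. Since $\V_jW$ is bounded in $H^{k-\ell-1}$, interpolation yields $\|\V_jW\|_{s_2+1}\lesssim t^{-\kappa_n}$, provided that
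\[ \Big(1-\frac{s_2+1}{k-\ell-1}\Big)(\kappa_{n-1}-4)\geq\kappa_n. \]
This holds for all $\kappa\geq k$ when $k$ is large in terms of $N$. Lemma \ref{lem:rad}(i) now proves \eqref{eq:induc}.

The negative speeds are treated symmetrically. As $\kappa_N=\kappa+\kappa/(N+2)$, we conclude that, for $T$ large,
\[ \|W(t)\|\leq Ct^{2-\kappa_N}\leq\tfrac12t^{-\kappa}. \]

\subsubsection{Control of the highest derivatives by the wave action}

The integer $k$ is now fixed, large with respect to $N$ and $\ell$. The functions $V$, $B$, $a$, $\Gamma$ and $f=V-iB$ refer to $U$, while $\zeta^a$ and $f^a$ refer to $U^a$. The following lemma is proved in Appendix \ref{app:B}.

\begin{lem}\label{lem:top}
Let $h=\px^k\zeta$ and $\psi=\re(\Gamma'\px^kf)$. With bounds depending only on $k$ and $E_1$, one has $f\in H^{k+1/2}$ and
\begin{align}
\Gamma'\px^kf-(1+i\Hi)\psi&\in H^1,\label{eq:t1}\\
D_th+(k+2)V_xh-B_x\Hi h-\Lambda\psi&\in H^{1/2},\label{eq:t2}\\
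D_t\psi+(k+1)V_x\psi+B_x\Hi\psi+ah&\in H^1.\label{eq:t3}
\end{align}
\end{lem}

We call a quantity \emph{negligible} if it is $O(t^{-\vartheta\kappa})$ for some $\vartheta>0$ depending only on $k$. Define
\[ p=\sqrt a\,\px^k(\zeta-\zeta^a),\qquad q=\Lambda^{1/2}\re\big(\Gamma'\px^k(f-f^a)\big). \]
With $\nu_1=(k+2)V_x-\frac{D_ta}{2a}$ and $\nu_2=(k+\frac32)V_x$, define also
\[ F_1=D_tp+\nu_1p-B_x\Hi p-\sqrt a\,\Lambda^{1/2}q,\qquad F_2=D_tq+\nu_2q+B_x\Hi q+\sqrt a\,\Lambda^{1/2}p. \]
By Lemma \ref{lem:top}, $p,q$ are bounded in $L^2$, and $F_1,F_2$ are bounded in $H^{1/2}$. Here we use that $U^a$ is smooth, and that $[\Lambda^{1/2},V]\px-\frac12V_x\Lambda^{1/2}$ has order $-1/2$.

On the other hand, $W$ is negligible in $H^{k-1}$. By \eqref{WW} and Lemma \ref{lem:local}, $p$, $q$ and their time derivatives are negligible in $H^{-2\ell-4}$, and so $F_1,F_2$ are negligible in $H^{-2\ell-5}$. By interpolation, $\|F_1\|$, $\|F_2\|$, $\|p\|_{-1/2}$ and $\|q\|_{-1/2}$ are negligible.

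Let $m$ and $n$ be real functions, bounded in $W^{\ell,\infty}$ together with their time derivatives. Commutators with $\Hi$ and $\Lambda^{1/2}$ have order at most $-1/2$, and $\Hi$ is skew-adjoint. Hence, up to negligible terms,
\begin{align*}
\frac d{dt}\int m(p^2+q^2)&=\int\big(D_tm+(V_x-\nu_1-\nu_2)m\big)(p^2+q^2)-\int m(\nu_1-\nu_2)(p^2-q^2),\\
\frac d{dt}\int np\,\Lambda^{-1/2}q&=-\int n\sqrt a\,(p^2-q^2).
\end{align*}
Friedrichs' mollifier lemma justifies these identities and shows that $p,q$ are continuous in $L^2$.

We now choose the weights. Let $V_j=V(Q_j)$ and
\[ \lambda=\sum_j\log\Big(1-\frac{V_j(z_j)}{c_j}\Big)-K_0(D)^{-1}\eta_\rad. \]
By Lemma \ref{lem:local} and Proposition \ref{prop:app}, $V=u_\rad+\sum_jV_j(z_j)+O(t^{-1})$ in $W^{1,\infty}$. Also $\partial_t\eta_\rad+\px K_0(D)u_\rad=O_\infty(t^{-1})$. The derivative $D_t$ of the $j$-th logarithm is $\frac{\dot X_j-V}{c_j-V_j}V_j'=V_j'+O(t^{-1})$. Therefore
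\[ D_t\lambda=V_x+O(t^{-1})\quad\text{in }L^\infty, \]
with a constant independent of $\kappa\geq k$. We take
\[ m=a^{-1/2}e^{(2k+5/2)\lambda},\qquad n=\frac{m(\nu_2-\nu_1)}{\sqrt a},\qquad H=\int m(p^2+q^2)+\int np\,\Lambda^{-1/2}q. \]
The weight $m$ is bounded above and below, and the second term of $H$ is negligible. Since $V_x-\nu_1-\nu_2=\frac{D_ta}{2a}-(2k+\frac52)V_x$, we obtain
\[ |H'|\leq\frac{C_1}t|H|+Ct^{-\vartheta\kappa},\qquad H(S)=0, \]
where $C_1$ and $\vartheta$ do not depend on $\kappa$. We fix $\kappa\geq\max(k,\kappa_*)$ such that $\vartheta\kappa\geq C_1+2$. Gronwall's lemma then gives $\|p\|^2+\|q\|^2\lesssim t^{-1}$.

By \eqref{eq:t1}, the function $\Gamma'\px^k(f-f^a)-(1+i\Hi)\Lambda^{-1/2}q$ is bounded in $H^1$. It is negligible in $H^{-2\ell-4}$, hence in $H^{1/2}$. For $T$ large, we conclude that
\[ \|\eta-\eta^a\|_{k+1}+\|f-f^a\|_{k+1/2}\leq1. \]
As $u=V+\zeta B$, Leibniz' rule bounds $\E_k(U)$ by a constant $E_0$ depending only on $k$ and $U^a$. This proves Proposition \ref{prop:unif}. \qed

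\appendix

\section{Appendix: the reference solution}\label{app:A}

We prove Proposition \ref{prop:app}. Throughout, $\tau=\log t$ and $y=x/t$. Note that $\partial_\tau-j$ is invertible on polynomials in $\tau$ when $j\neq0$.

\subsection{Expansion of the radiation}

Let $\Sigma$ be the space of smooth $b(y)$ such that $|\partial_y^nb|\leq C_n\langle y\rangle^{-1-n}$ for all $n$. We consider real formal series
\begin{equation}\label{eq:series}
O^0=\sum_{m\geq1}t^{-m/2}\sum_{|n|\leq m,\ n\equiv m\ (2)}U_{m,n}(\tau,y)e^{in\Theta}.
\end{equation}
Each $U_{m,n}$ is a polynomial in $\tau$ with coefficients in $\Sigma$, supported in $I$ if $n\neq0$.

A multiplier $P(D)$ with smooth symbol acts on such series by the usual WKB expansion
\[ P(D)\big(e^{int\phi}b(y)\big)\sim e^{int\phi}\sum_{j\geq0}t^{-j}P_jb,\qquad P_0=P(n\xi_*),\quad P_1=-iP'(n\xi_*)\partial_y-\tfrac{in}2P''(n\xi_*)\xi_*', \]
where the $P_j$ are differential operators. It follows from Taylor's formula for $P$ at $n\xi_*$, as \eqref{eq:calc} does. We include the logarithmic part of the phase in $b$, which only costs powers of $\tau$. Up to such powers, the remainder after $J$ terms is $O(t^{-J}\langle y\rangle^{-1})$, with all its derivatives.

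By the structure of the $\Phi_m$, the series $\Res(O^0)$ is again of the form \eqref{eq:series}. Its coefficients are
\begin{align}
\Res_{m,n}&=in\big(\xi_*\K(n\xi_*)-\Omega_*\big)U_{m,n}+\cdots\qquad(n\neq0),\label{eq:Rn}\\
\Res_{2j+2,0}&=\big(\partial_\tau-j+(\K(0)-y)\partial_y\big)U_{2j,0}+\cdots.\label{eq:R0}
\end{align}
The dots only involve the $U_{m',n'}$ with $m'<m$ in \eqref{eq:Rn}, and with $m'<2j$ in \eqref{eq:R0}. We examine the three kinds of harmonics.

\begin{itemize}
\item If $|n|\geq2$, the matrix in \eqref{eq:Rn} is invertible, because $K_0(n\xi_*)<K_0(\xi_*)=\Omega_*^2/\xi_*^2$.

\item If $n=0$ and $j\geq2$, we diagonalize $\K(0)$, whose eigenvalues are $\pm1$. The operator $j+(y\mp1)\partial_y$ has the right inverse
\[ F\mapsto\int_0^1\varsigma^{j-1}F(\pm1+\varsigma(y\mp1))\,d\varsigma, \]
which preserves $\Sigma$. By descending induction on the degree in $\tau$, the operator in \eqref{eq:R0} has a real linear right inverse.

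\item If $n=1$, the matrix has kernel $\mathbb Cr$. Its range is the kernel of the linear form $l=\frac12(1,\Omega_*/\xi_*)$, and $l\cdot r=1$. Put $\mathbf N(\xi)=\xi\K(\xi)$. We differentiate $\mathbf Nr=\Omega_*r$ twice with respect to $\xi_*$, using $d\Omega_*/d\xi_*=y$. This gives
\[ l\cdot(\mathbf N'-y)r=0,\qquad l\cdot\big[(\mathbf N'-y)\partial_yr+\tfrac12\xi_*'\mathbf N''r\big]=\tfrac12. \]
So a term $A_jr$ in $U_{2j+1,1}$ contributes $(\partial_\tau-j-i\gamma|A|^2)A_j$ to the linear part of $l\cdot\Res_{2j+3,1}$.
\end{itemize}

At stage $j\geq0$, we determine $A_j=l\cdot U_{2j+1,1}$, all the $U_{2j+2,n}$, and all the $U_{2j+3,n}$ except for $l\cdot U_{2j+3,\pm1}$. We choose them so as to cancel $\Res_{2j+2,n}$ for $n\neq0$, $\Res_{2j+4,0}$, and all the $\Res_{2j+3,n}$. The only solvability condition is $l\cdot\Res_{2j+3,1}=0$.

\emph{Stage $0$.} This is the classical computation of the cubic frequency shift (compare \cite{HO}). We take $U_{1,1}=Ar$, $U_{2,2}=A^2\mathbf p_2$ and $U_{2,0}=|A|^2\mathbf p_0$, where
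\[ \mathbf p_2=-\Big(\K(2\xi_*)-\frac{\Omega_*}{\xi_*}\Big)^{-1}\Phi_2(\xi_*,\xi_*)[r,r],\qquad\mathbf p_0=-2(\K(0)-y)^{-1}\Phi_2(\xi_*,-\xi_*)[r,r]. \]
The choice of $\mathbf p_0$ cancels $\Res_{4,0}$, because the operator in \eqref{eq:R0} is $\partial_\tau+\partial_y\circ(\K(0)-y)$ for $j=1$. The condition $l\cdot\Res_{3,1}=0$ holds if we define
\begin{equation}\label{eq:gamma}
\gamma=\xi_*\,l\cdot\Big(2\Phi_2(\xi_*,0)[r,\mathbf p_0]+2\Phi_2(-\xi_*,2\xi_*)[r,\mathbf p_2]+3\Phi_3(\xi_*,\xi_*,-\xi_*)[r,r,r]\Big).
\end{equation}
This function is real, since the symbols are. The coefficients $U_{1,n}$, $U_{2,n}$ and $U_{3,\pm3}$ are independent of $\tau$ and supported in $I$.

\emph{Stage $j\geq1$.} Up to terms which are already known, $U_{2j+2,2}$ equals $2AA_j\mathbf p_2$, and $U_{2j+2,0}$ is the image of $\re(\bar AA_j)$ by a real linear operator. The higher even harmonics do not depend on $A_j$.

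In the nonlinear part of $l\cdot\Res_{2j+3,1}$, the unknown $A_j$ only enters through interactions of orders $(1,2j+2)$, $(2,2j+1)$ and $(1,1,2j+1)$. The differential of $A\mapsto|A|^2A$ in the direction $A_j$ is $|A|^2A_j+2A\re(\bar AA_j)$. Hence these interactions add up to $i\gamma|A|^2A_j+iA\,\mathcal T_j\re(\bar AA_j)$, where the linear operator $\mathcal T_j$ maps real functions to real functions. The solvability condition therefore reads
\[ (\partial_\tau-j)A_j+iA\,\mathcal T_j\re(\bar AA_j)=F_j, \]
where $F_j$ is known and supported in $I$. This equation is triangular, and it is solved by
\[ A_j=(\partial_\tau-j)^{-1}\Big(F_j-iA\,\mathcal T_j(\partial_\tau-j)^{-1}\re(\bar AF_j)\Big). \]

We have obtained a formal solution $O^0$. Outside $I$, it reduces to a \emph{tail}, by which we mean a formal solution of the form $\sum_{j\geq2}t^{-j}O_j(\tau,y)$.

\subsection{Insertion of a solitary wave}

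The tail need not vanish along the solitary waves, so their interaction must also be expanded to all orders. Fix $c_0$ with $1<c_0<\min_j|c_j|$. Let $c>c_0$ be one of the speeds, with position $x_c$, and let $O^-$ be a tail on $[c_0,+\infty)$.

On this half-line, \eqref{eq:R0} is a regular differential equation in $y$, and the functions $(y\mp1)^{-j}$ satisfy the bounds defining $\Sigma$. So, for any polynomials $d_j(\tau)$ with values in $\R^2$, there is a unique tail $O^+$ on $[c_0,+\infty)$ such that $O_j^+-O_j^-=d_j$ at $y=c$ for all $j\geq2$. With the notation of Section \ref{sec:PS}, we look for
\begin{equation}\label{eq:inner}
U=O^-+Q(z)+\chi(z)(O^+-O^-)+\sum_{j\geq2}t^{-j}Z_j(\tau,z),\qquad z=x-X(t),
\end{equation}
where
\[ \dot X=c+\sum_{j\geq2}t^{-j}e_j(\tau),\qquad X(t)=ct+x_c-\int_t^{+\infty}(\dot X-c). \]
Here $e_j$ and $Z_j$ are polynomials in $\tau$, with coefficients in $\R$ and in $\Loc$ respectively.

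We expand $O^\pm$ at $y=c$ and $\Phi$ at $Q$. This gives $\Res(U)\sim\sum_{j\geq2}t^{-j}G_j(\tau,z)$, where each $G_j$ is a polynomial in $\tau$. Its coefficients belong to $\Loc$. Indeed, replace $Q$ and the $Z_i$ by $0$, and $\chi$ by $1$, in the finitely many multilinear terms which form $G_j$. By Lemma \ref{lem:local}, this changes $G_j$ on $\{z>0\}$ by $O(e^{-bz})$ for all $b<\eps/2$, with all derivatives. The result is a coefficient of the expansion of $\Res(O^+)$, so it is zero. For $z<0$, we argue in the same way with $O^-$.

We start with $d_j=e_j=Z_j=0$ and cancel the $G_j$ in turn. Initially $G_2=-\A\big(O_2^-(\tau,c)\big)$, so $(G_2,\sigma Q)=0$ by Corollary \ref{cor:solve}(i). Assume that $G_i=0$ for all $i<j$. We make two corrections.
\begin{itemize}
\item If $j\geq3$, we add a polynomial $e(\tau)$ to $e_{j-1}$, and $e(\tau)Q^\sharp$ to $Z_{j-1}$. Since $\A Q^\sharp=-Q'$, the $G_i$ with $i<j$ are unchanged. The coefficient $G_j$ changes by $(\partial_\tau+1-j)e\,Q^\sharp$. All other effects, including the displacement of $X$ in the tails, are of order $t^{-j-1}$ or smaller. As $(Q^\sharp,\sigma Q)\neq0$, we can choose $e$ so that $(G_j,\sigma Q)=0$.
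\item By Corollary \ref{cor:solve}(ii), we now have $G_j=\A(Z_j+\chi d_j)$ for some $Z_j$ and $d_j$. Inserting them in \eqref{eq:inner} cancels $G_j$ and does not affect the lower orders.
\end{itemize}
Each coefficient is modified at most twice, so this defines a formal solution \eqref{eq:inner}.

\subsection{Summation}

We insert the solitary waves with positive speeds in increasing order. For the first one, $O^-$ is the tail of $O^0$. For each of the next ones, $O^-$ is the tail $O^+$ of the previous one. We proceed symmetrically with the negative speeds.

We sum all the series by Borel's procedure, so that the expansions can be differentiated. Then we define $U^a$ as $O^0$ plus, for each solitary wave, the last three terms of \eqref{eq:inner}.

Where $|z_j|\leq\sqrt t$, we have $|y-c_j|\lesssim t^{-1/2}$. There, the expansion of the previous paragraph shows that $\Res(U^a)$ is $O(t^{-n})$ for all $n$. The Taylor remainders are estimated by Lemma \ref{lem:local} with polynomial weights. Where $|z_j|\geq\sqrt t$ for all $j$, the same lemma shows that $\Res(U^a)$ differs by $O(e^{-\delta\sqrt t})$ from the residual of $O^0$ or of a tail, which is $O(t^{-n})$ for all $n$. These bounds hold in $L^2$ for all derivatives, and (i) follows.

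Properties (ii)--(iv) can be read off from the expansions. In (iii), we take $b_{\pm1}=U_{1,\pm1}+t^{-1}U_{3,\pm1}$, and $b_n=U_{2,n}$ for $n=0,\pm2$. What remains consists of the terms $t^{-3/2}U_{3,\pm3}e^{\pm3i\Theta}$, which carry no logarithm in their amplitudes, and of terms bounded by $t^{-2}$ times a power of $\log t$. \qed

\section{Appendix: the highest derivatives}\label{app:B}

We prove Lemma \ref{lem:top}. Every membership in a Sobolev space below comes with a bound depending only on $k$ and $E_1$. We know that $\zeta,u\in H^k$, and that $f,a-1\in H^3$ by Lemma \ref{lem:local}. Note that, for any complex function $g$,
\begin{equation}\label{eq:Pi}
\im g=\Hi\re g+\im\Pi g.
\end{equation}

The function $U_x$ solves the linearized equation, and its good unknown is $(\zeta,V_x)$. Together with $\eta_t=B-\zeta V$, this gives
\begin{equation}\label{eq:euler}
D_t\zeta=B_x-\zeta V_x,\qquad D_tV=-a\zeta,\qquad D_tB=a-1.
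\end{equation}

\emph{Step 1: a gain of regularity.} Let $g\in H^n$ be a holomorphic trace, with $3\leq n\leq k$. By Lemma \ref{lem:cauchy}(i), $g_n=(\Gamma'^{-1}\px)^ng$ is a holomorphic trace. By Leibniz' rule, $\px^ng-\Gamma'^ng_n\in H^1$. Lemma \ref{lem:cauchy}(ii) then gives
\begin{equation}\label{eq:gain}
\Pi(m\,\px^ng)\in H^1\ \text{ for }m\in W^{3,\infty},\qquad \Pi(mg)\in H^{n+1}\ \text{ for }m\in\mathbb C+H^{n+1}.
\end{equation}

\emph{Step 2: regularity of $f$.} Recall that $\re(\Gamma'f)=u\in H^k$. If $f\in H^n$ with $n<k$, then \eqref{eq:gain} and \eqref{eq:Pi} give $\Gamma'f\in H^{n+1}$. So $f\in H^k$ by induction. Next, \eqref{eq:t1} follows from \eqref{eq:Pi} and the first part of \eqref{eq:gain} with $n=k$. Since $\psi-(\px^ku-B\px^k\zeta)\in H^1$, we have $\psi\in H^{1/2}$, and thus $f\in H^{k+1/2}$.

\emph{Step 3: regularity of $a$.} The function $\theta_t$ solves \eqref{eq:stream} with datum $u_t-\px(B\eta_t)$. So the trace $\tilde f$ of $\partial_t(\theta_Y+i\theta_x)$ is a holomorphic trace. The chain rule gives $\tilde f=D_tf-\bar ff_1$, where $f_1=f_x/\Gamma'$. By \eqref{eq:euler}, this reads
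\[ i\big(a|\Gamma'|^2-1\big)=-\zeta-\Gamma'\tilde f-\Gamma'\bar ff_1. \]
If $a-1\in H^n$ with $3\leq n<k$, then $\tilde f\in H^n$ and $f_1\in H^n$. By \eqref{eq:gain}, $\Pi$ maps the right side to $H^{n+1}$. The left side is purely imaginary, so it belongs to $H^{n+1}$ by \eqref{eq:Pi}. Hence $a-1\in H^k$.

\emph{Step 4: the equations.} Since $f\in H^{k+1/2}$, Leibniz' rule gives more precisely
\[ \Gamma'^{k+1}f_k-\big(\Gamma'\px^kf-if_x\px^{k-1}\zeta\big)\in H^{3/2}. \]
We apply Lemma \ref{lem:cauchy}(ii) with $n=2$, and then \eqref{eq:Pi}. This yields
\begin{equation}\label{eq:fine}
\px^kB-\zeta\px^kV=-\Hi\psi+(B_x\Hi-V_x)\px^{k-1}\zeta\mod H^{3/2}.
\end{equation}

Differentiating the first equation of \eqref{eq:euler} $k$ times, we get
\[ D_th=\px(\px^kB-\zeta\px^kV)-(k+1)V_xh\mod H^{1/2}. \]
Since $\px\Hi+\Lambda$ has order $-1$, inserting \eqref{eq:fine} gives \eqref{eq:t2}.

The two other equations of \eqref{eq:euler} give, modulo $H^1$,
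\begin{align*}
D_t\px^kV&=-ah-\zeta\px^ka-(k+1)V_x\px^kV,\\
D_t\px^kB&=\px^ka-kV_x\px^kB-B_x\px^kV.
\end{align*}
As $\psi=\px^kV+\zeta\px^kB$, the terms in $\px^ka$ cancel in $D_t\psi$, and
\[ D_t\psi=-ah-(k+1)V_x\psi+B_x(\px^kB-\zeta\px^kV)\mod H^1. \]
Using \eqref{eq:fine} once more, we obtain \eqref{eq:t3}. \qed

\end{document}
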